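\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amssymb,enumitem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Pb}{\overline{\Phi}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{Limits of many-server queues with arbitrary service times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K25; 60F05; Secondary 60H20; 60G10}
\keywords{Halfin--Whitt regime; steady state; stochastic Volterra equation; probability of delay}

\begin{abstract}
We prove that the steady state of the $GI/GI/N$ queue converges in the Halfin--Whitt regime for every service time distribution with finite mean. The limit is the minimal solution of a nonlinear Volterra equation driven by stationary Gaussian noise, and it also describes the long-time behaviour of the time-dependent equation. Consequently, the probability of delay has a limit in $(0,1)$ if and only if the square-root staffing rule holds. This limit always lies between an explicit Gaussian tail and $e$ times that tail. The convergence theorem extends to non-renewal arrivals and to interarrival times with infinite variance.
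\end{abstract}

\maketitle

\section{Introduction}

\subsection{Framework}
Let $A$ be a stationary, ergodic and simple point process on $\R$ with intensity $\lambda$ and points $\dots<a_0\le 0<a_1<\dots$. Customer $j$ arrives at time $a_j$ at a station with $N>\lambda$ servers, which serve in order of arrival. The service times $\eta_j$ are i.i.d.\ and independent of $A$. Their law $F$ is supported on $(0,\infty)$ and has mean one. We also write $F$ for the distribution function, and $\Fb=1-F$. Customer $j$ enters service at time
\begin{equation}\label{eq:rec}
 s_j=\max\big\{a_j,\ \text{the $N$-th largest of }(s_i+\eta_i)_{i<j}\big\}.
\end{equation}
If only the customers $i\ge -n$ are admitted, the resulting times increase with $n$. By Loynes' theorem their limits are finite, see \cite{Lo} and \cite[Section 2.3]{BB}. These limits solve \eqref{eq:rec}, and we call them the \emph{steady state}. For renewal arrivals this is the classical steady state of the $GI/GI/N$ queue \cite{KW}. Let
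\[
 Z(t)=\#\{j:\ a_j\le t<s_j+\eta_j\}
\]
be the number of customers in the system. Let $W$ be the waiting time of a typical customer, that is, $s_0-a_0$ under the Palm probability $\P^0$ of $A$.

Halfin and Whitt \cite{HW} studied the regime $\lambda\to\infty$, $N=\lambda+\beta\sqrt\lambda+o(\sqrt\lambda)$ for exponential service times. They showed that $(Z(0)-N)/\sqrt\lambda$ converges in law, and that this is exactly the regime in which the probability of delay has a nondegenerate limit. They left open what happens for general service times. We answer this question with no assumption on $F$ beyond the finite mean, which is needed for the queue to be stable.

\subsection{Volterra formulation}
Reed \cite{Re} observed that counting customers by the times at which they enter service leads to a convolution equation. In steady state, the centred and rescaled process $Z$ solves an equation of the form
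\begin{equation}\label{eq:V}
 X(t)=\zeta(t)+\int_{(0,\infty)}X(t-x)^+\,F(dx),\qquad t\in\R,
\end{equation}
with a stationary forcing term $\zeta$, see Proposition \ref{prop:queue}. We allow solutions with values in $(-\infty,\infty]$. The iteration of the right-hand side, started from $\zeta$, increases pathwise to the \emph{minimal solution}. Each iterate is a nondecreasing and convex function of $\zeta$, and hence so is the minimal solution.

\subsection{Limit distributions}
On finite time intervals the Halfin--Whitt limit is well understood. See \cite{PR} for phase-type service times, \cite{Re} for general $F$, and \cite{KR} for a measure-valued description. Much less is known in steady state. Convergence was proved for deterministic service times in \cite{JMM} and for lattice distributions with finite support in \cite{GM}. The most general result known to us is due to Aghajani and Ramanan \cite{AR19,AR20}, who construct an infinite-dimensional Markov process and prove its ergodicity. They require a smooth density with bounded hazard rate, conditions on the derivative of the density, and a finite moment of order $3+\e$. This excludes the uniform distribution, Gamma and Weibull distributions with shape less than one, and Pareto distributions with index at most three. For general $F$ only tightness was known: under a moment of order $2+\e$ by Gamarnik and Goldberg \cite{GG}, and under a moment of order $1+\e$ by Goldberg and Li \cite{GL}.

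We work instead directly with \eqref{eq:V}. For the time-dependent equation we use an argument of Bianchi, Bonaccorsi and Friesen \cite{BBF}, which gives limit distributions of stochastic Volterra equations without a Markovian lift. There, a solution observed after a given time is viewed as a solution with a new forcing term. The distance between two solutions is then bounded by the difference of their forcing terms, convolved with a resolvent. This resolvent has to be integrable, which for \eqref{eq:V} would require a kernel of mass less than one. We therefore apply the argument to the damped kernel $\kappa F$ with $\kappa<1$. For the steady state we prove that the damping can be removed \emph{uniformly in $\lambda$}. The reason is a conservation law: Little's law fixes the mean of $X^-$, while damping can only increase $X^-$. The monotone iteration itself is classical. It underlies Loynes' construction and Hopf's maximal ergodic lemma \cite{Kr}, and conservation of the mean in a related obstacle problem is used in \cite{LMPU}.

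Let $\lambda$ run through a sequence tending to infinity. We indicate the dependence on $\lambda$ by an index, and impose the following conditions.
\begin{enumerate}[leftmargin=*]
\item[(A1)] $F$ is a probability distribution on $(0,\infty)$ with mean one, not depending on $\lambda$.
\item[(A2)] There are $b_\lambda>0$ with $b_\lambda/\lambda\to0$ and $\sqrt\lambda/b_\lambda\to\sigma\in[0,\infty)$ such that
\[
 \widehat A^\lambda(s,t]=\big(A^\lambda(s,t]-\lambda(t-s)\big)/b_\lambda
\]
converges in finite-dimensional distributions to the increments of a c\`adl\`ag process $(L(t))_{t\in\R}$. For each $x>0$ the sequence $\widehat A^\lambda(0,x]$ is uniformly integrable. The function $v(x)=\sup_\lambda\E|\widehat A^\lambda(0,x]|$ is locally bounded, and $v(x)/x\to0$ as $x\to\infty$.
\item[(A3)] $N_\lambda>\lambda$ and $\beta_\lambda:=(N_\lambda-\lambda)/b_\lambda\to\beta\in(0,\infty)$.
\end{enumerate}
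Let $G$ be a centred stationary Gaussian process, independent of $L$, with covariance
\[
 \varrho(t)=\int_0^\infty F(x)\Fb(x+|t|)\,dx .
\]
Since $\varrho(0)-\varrho(t)\le|t|$, we may take $G$ continuous. The limiting forcing term is
\begin{equation}\label{eq:zeta}
 \zeta(t)=-\beta+\int_{(0,\infty)}\big(L(t)-L(t-x)\big)F(dx)+\sigma G(t).
\end{equation}

\begin{Theorem}[general arrivals]\label{thm:1}
Assume (A1)--(A3), and let $X$ be the minimal solution of \eqref{eq:V} with the forcing term \eqref{eq:zeta}.
\begin{enumerate}
\item[(a)] $X$ is stationary, $X(0)<\infty$ a.s., and $\E[X(0)^-]=\beta$. It is the only solution that is jointly stationary with $\zeta$ and satisfies this identity.
\item[(b)] $(Z^\lambda-N_\lambda)/b_\lambda$ converges to $X$ in finite-dimensional distributions.
\end{enumerate}
\end{Theorem}

Condition (A2) holds for renewal arrivals with finite variance, see Lemma \ref{lem:renewal}. It also holds for interarrival times with a Pareto tail of index $\nu\in(1,2)$, with $b_\lambda=\lambda^{1/\nu}$. In that regime convergence was known for deterministic service times \cite{HR}, and tightness for more general ones \cite{GL}.

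The next result extends the theorem of Halfin and Whitt to all service distributions. Let $\Pb$ be the tail of the standard normal law.

\begin{Theorem}[renewal arrivals]\label{thm:2}
Assume (A1). Let the interarrival times be i.i.d.\ copies of $T/\lambda$, where $T>0$ has mean one and variance $c^2<\infty$. Suppose that
\[
 z:=1+(c^2-1)\int_0^\infty\Fb(x)^2\,dx>0,
\]
which excludes only the $D/D/N$ queue. Define $X$ as above with $\sigma=1$ and $L=cB$, where $B$ is a two-sided Brownian motion, and put $p(\beta)=\P(X(0)>0)$.
\begin{enumerate}
\item[(a)] $p$ is a continuous and strictly decreasing bijection from $(0,\infty)$ to $(0,1)$, and
\begin{equation}\label{eq:bounds}
 \Pb(\beta/\sqrt z)\ \le\ p(\beta)\ \le\ e\,\Pb(\beta/\sqrt z).
\end{equation}
\item[(b)] For any choice of $N_\lambda>\lambda$, the probability $\P^0(W^\lambda>0)$ converges to a limit in $(0,1)$ if and only if $(N_\lambda-\lambda)/\sqrt\lambda$ converges to some $\beta\in(0,\infty)$. In this case the limit is $p(\beta)$, and $\sqrt\lambda\,W^\lambda$ converges in law to $X(0)^+$.
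\end{enumerate}
\end{Theorem}

For Poisson arrivals $z=1$, so the service distribution changes the limiting probability of delay by at most a factor $e$. Goldberg \cite{Go} obtained an upper bound $\exp(-\e\beta^2)$ for large $\beta$, with $\e$ depending on the first three moments. The bounds \eqref{eq:bounds} identify the exact exponent. We do not prove convergence of moments, nor a rate of convergence.

\subsection{Characterization of limit distributions}
Taking $\lambda\to\infty$ before $t\to\infty$ leads to the one-sided equation
\begin{equation}\label{eq:one}
 Y(t)=\zeta(t)+g(t)+\int_{(0,t]}Y(t-x)^+\,F(dx),\qquad t\ge0,
\end{equation}
where $g$ carries the initial state. The renewal measure $U=\sum_{n\ge0}F^{*n}$ is locally finite. Hence, for locally bounded forcing, \eqref{eq:one} has a unique locally bounded solution, and it is again the increasing limit of the iteration. As in \cite{BBF}, the limit distribution depends on $g$ only through its limit at infinity.

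\begin{Theorem}\label{thm:3}
Assume (A1)--(A3) and that $\zeta$ has locally bounded paths. Let $g$ be a measurable process with locally bounded paths such that $g(t)\to g(\infty)$ a.s., for a constant $g(\infty)<\beta$. Let $X$ be the minimal solution of \eqref{eq:V} with forcing term $\zeta+g(\infty)$. Then $Y(t)-X(t)\to0$ in probability as $t\to\infty$.
\end{Theorem}

This applies to the process limit of \cite{Re}, see Remark \ref{rem:Reed}. Thus the limits $\lambda\to\infty$ and $t\to\infty$ can be interchanged for every $F$.

\subsection{Structure of this work}
Section \ref{sec:ex} treats renewal arrivals and deduces Theorem \ref{thm:2} from Theorem \ref{thm:1}. Section \ref{sec:res} studies \eqref{eq:V} for a general stationary forcing term and contains the main estimate. Section \ref{sec:queue} derives the Volterra equation of the queue and the limit of its forcing term. Theorems \ref{thm:1} and \ref{thm:3} are proved in Section \ref{sec:lim}. A lemma on weak convergence is given in the appendix.

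\section{Examples with renewal arrivals}\label{sec:ex}

\subsection{Finite and infinite variance}
In this section $T>0$ has mean one, and $A^\lambda$ is the stationary renewal process with gaps distributed as $T/\lambda$.

\begin{Lemma}\label{lem:renewal}
Condition (A2) holds, and $\zeta$ has locally bounded paths, in each of the following cases.
\begin{enumerate}
\item[(a)] $T$ has variance $c^2<\infty$. Then $b_\lambda=\sqrt\lambda$, $\sigma=1$ and $L=cB$.
\item[(b)] $t^\nu\,\P(T>t)$ converges to a positive constant, where $1<\nu<2$. Then $b_\lambda=\lambda^{1/\nu}$, $\sigma=0$, and $L$ is a centred $\nu$-stable L\'evy process.
\end{enumerate}
\end{Lemma}
\begin{proof}
Put $\nu=2$ in case (a). The convergence of $\widehat A^\lambda$ is the classical limit theorem for renewal counting processes \cite[Section 7.3]{Wh}. Since $|L(s)|=O(1+|s|)$ a.s., $\zeta$ is locally bounded. It remains to check the moment conditions. For $u\ge0$,
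\[
 \E e^{-uT}\le1-u+\E\min\{uT,u^2T^2\}\le\exp(-u+Cu^\nu).
\]
Let $A=A^1$. If $A(0,t]>n$, then the $n$ gaps after $a_1$ sum to at most $t$. Chernoff's bound with $u=t^{-1/\nu}$ gives, for large $t$ and all integers $n\ge t$,
\[
 \P(A(0,t]>n)\le\exp\big(-u(n-t)+Cnu^\nu\big)\le\exp\big(C-u(n-t)/2\big).
\]
So $t^{-1/\nu}(A(0,t]-t)^+$ is uniformly integrable for large $t$. As $A(0,t]-t$ is centred, $\E|A(0,t]-t|\le C't^{1/\nu}$ for large $t$. For the remaining $t$ this follows from the trivial bound $2t$. Hence $v(x)\le C'x^{1/\nu}$. Finally, $\widehat A^\lambda(0,x]$ and its limit are both centred. Therefore the negative parts converge in law together with their means, and they are uniformly integrable as well.
\end{proof}

\begin{Proposition}\label{prop:palm}
In both cases assume (A1) and (A3). Let $Z_0^\lambda=Z^\lambda(0)-1$ under $\P^0$ be the number of customers found by an arrival. Then, in law,
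\[
 (Z_0^\lambda-N_\lambda)/b_\lambda\to X(0),\qquad \lambda W^\lambda/b_\lambda\to X(0)^+ .
\]
\end{Proposition}
\begin{proof}
Let $f$ be bounded and Lipschitz, and put $f_\lambda(n)=f((n-N_\lambda)/b_\lambda)$. The Palm inversion formula gives
\[
 \E f_\lambda(Z^\lambda(0))=\lambda\,\E^0\int_0^{a_1}f_\lambda(Z^\lambda(t))\,dt .
\]
Let $D$ be the number of departures in $(0,a_1]$. Departures have intensity $\lambda$, so $\E^0D=1$. On $[0,a_1)$ we have $|Z^\lambda(t)-Z_0^\lambda|\le1+D$. Moreover, $\lambda a_1$ has the law of $T$ and is independent of $Z_0^\lambda$. Thus
\[
 \big|\E f_\lambda(Z^\lambda(0))-\E^0f_\lambda(Z^\lambda_0)\big|\le C\,\E^0\big[\lambda a_1\min\{1,(1+D)/b_\lambda\}\big]\to0 ,
\]
and the first assertion follows from Theorem \ref{thm:1}.

For the second we use the argument of \cite{HN}. For $k\ge1$, we have $Z^\lambda(0)-N_\lambda\ge k$ exactly when customer $1-k$ is still waiting at time $0$. The waiting time of this customer has the law of $W^\lambda$ and is independent of $a_{1-k}$. For $x>0$ and $k=\lceil xb_\lambda\rceil$, the law of large numbers gives $-\lambda a_{1-k}/b_\lambda\to x$ in probability. Hence, for each $\e>0$, the probability that $(Z^\lambda(0)-N_\lambda)/b_\lambda\ge x$ lies between $\P^0(\lambda W^\lambda/b_\lambda>x+\e)-o(1)$ and $\P^0(\lambda W^\lambda/b_\lambda>x-\e)+o(1)$. This proves the claim.
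\end{proof}

\subsection{The probability of delay}
\begin{proof}[Proof of Theorem \ref{thm:2}]
\textit{Step 1.} The process $\zeta$ is Gaussian with mean $-\beta$ and covariance
\[
 r(t)=\int_0^\infty\big(F(x)+c^2\Fb(x)\big)\Fb(x+|t|)\,dx\ \ge0,\qquad r(0)=z .
\]
Put $\xi=(\zeta(0)+\beta)/\sqrt z$. Then $\zeta(t)=\zeta'(t)+\xi\,r(t)/\sqrt z$, where $\zeta'$ is independent of $\xi$. Given $\zeta'$, we have
\[
 X(0)=-\beta+\sqrt z\,\xi+\chi(\xi),
\]
where $\chi$ is the integral in \eqref{eq:V}. Since $r\ge0$, the function $\chi$ is nondecreasing and convex. It is finite almost everywhere by Theorem \ref{thm:1}, hence finite everywhere and continuous. It follows that $X(0)$ has a density bounded by $(2\pi z)^{-1/2}$, and that it charges every open interval. In particular $0<p(\beta)<1$.

\textit{Step 2.} The lower bound in \eqref{eq:bounds} follows from $X(0)\ge\zeta(0)$. Let $H=\{X(0)>0\}$. On the complement of $H$ we have $X(0)^-\le-\zeta(0)$, so
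\[
 \beta=\E[X(0)^-]\le-\E[\zeta(0)\1_{H^c}]=\beta+\E[\zeta(0)\1_H].
\]
This is Hopf's maximal inequality, and it says that $\E[\xi\,|\,H]\ge\beta/\sqrt z$. The function $\log\Pb$ is decreasing and concave, and $\Pb(\xi)$ is uniform on $(0,1)$. As in Gr\"unbaum's inequality \cite{Gr}, Jensen's inequality gives
\[
 \log\Pb(\beta/\sqrt z)\ge\E[\log\Pb(\xi)\,|\,H]\ge\frac1{p(\beta)}\int_0^{p(\beta)}\log u\,du=\log p(\beta)-1 .
\]

\textit{Step 3.} Write $X^\beta$ for the solution with parameter $\beta$ and fixed noise. The map $\beta\mapsto X^\beta(0)$ is finite and convex, hence continuous. By Step 1, $p$ is continuous. For $\beta'>\beta$ we have $X^{\beta'}(0)\le X^\beta(0)-(\beta'-\beta)$, so
\[
 p(\beta)-p(\beta')\ge\P\big(0<X^\beta(0)\le\beta'-\beta\big)>0 .
\]
By \eqref{eq:bounds}, $p(\infty)=0$. Step 1 and Markov's inequality give $1-p(\beta)\le\e(2\pi z)^{-1/2}+\beta/\e$ for every $\e>0$, so $p(0+)=1$. This proves (a).

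\textit{Step 4.} By \eqref{eq:rec}, $W^\lambda>0$ if and only if $Z_0^\lambda\ge N_\lambda$. If $\beta_\lambda\to\beta\in(0,\infty)$, Proposition \ref{prop:palm} and Step 1 give $\P^0(W^\lambda>0)\to p(\beta)$, as well as the limit of $\sqrt\lambda\,W^\lambda$. By \eqref{eq:rec}, waiting times decrease when servers are added. Comparing with $\lceil\lambda+\beta'\sqrt\lambda\rceil$ servers, we see that $\P^0(W^\lambda>0)$ tends to $1$ if $\beta_\lambda\to0$, and to $0$ if $\beta_\lambda\to\infty$. Assertion (b) now follows from (a) by passing to subsequences.
\end{proof}

\begin{Example}
For exponential service times, \eqref{eq:V} becomes $dX=(X^--\beta)\,dt+\sqrt{1+c^2}\,dB'$ for a Brownian motion $B'$. This is the diffusion of \cite{HW}. For deterministic service times it reads $X(t)=\zeta(t)+X(t-1)^+$. Then $X(0)^+$ is the maximum of a Gaussian random walk, as in \cite{JMM}.
\end{Example}

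\section{Resolvents and stationary equations}\label{sec:res}

We realize stationary processes on a probability space with a measurable, measure-preserving flow $(\theta_t)_{t\in\R}$. A random variable $f$ is identified with the process $f(t)=f\circ\theta_t$. For nonnegative or integrable $f$ put
\[
 Kf=\int_{(0,\infty)}f(-x)\,F(dx).
\]
The operator $K$ is positive, fixes constants, preserves expectations, and is a contraction on each $L^q$. Equation \eqref{eq:V} reads $X=\zeta+KX^+$.

\subsection{Damped equations}
For $0\le\kappa<1$ let $R_\kappa=\sum_{n\ge0}\kappa^nK^n$. This resolvent is the convolution with a measure of mass $(1-\kappa)^{-1}$. Part (c) below is the contraction estimate of \cite{BBF} in the present setting.

\begin{Lemma}\label{lem:damped}
Let $\zeta\in L^1$ and $0\le\kappa<1$.
\begin{enumerate}
\item[(a)] The equation $X_\kappa=\zeta+\kappa KX_\kappa^+$ has a unique solution in $L^1$, and $\|X_\kappa\|_1\le\|\zeta\|_1/(1-\kappa)$. The iterates $X_\kappa^{(0)}=\zeta$, $X_\kappa^{(n+1)}=\zeta+\kappa K(X_\kappa^{(n)})^+$ increase to $X_\kappa$, and $\|X_\kappa-X_\kappa^{(n)}\|_1\le\kappa^{n+1}\|X_\kappa\|_1$.
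\item[(b)] If $V$ takes values in $(-\infty,\infty]$ and $V\ge\zeta+\kappa KV^+$, then $V\ge X_\kappa$.
\item[(c)] If $X_\kappa'$ is the solution for $\zeta'\in L^1$, then $|X_\kappa-X'_\kappa|\le R_\kappa|\zeta-\zeta'|$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The map $V\mapsto\zeta+\kappa KV^+$ preserves order, is $\kappa$-Lipschitz on $L^1$, and sends $0$ to $\zeta$. This gives (a). In (b), induction shows that $V\ge X^{(n)}_\kappa$ for all $n$. For (c), iterate $|X_\kappa-X_\kappa'|\le|\zeta-\zeta'|+\kappa K|X_\kappa-X'_\kappa|$.
\end{proof}

By (b), $X_\kappa$ increases with $\kappa$ and lies below every solution of \eqref{eq:V}. By monotone convergence, $\lim_{\kappa\uparrow1}X_\kappa$ solves \eqref{eq:V}. It is therefore the minimal solution.

\subsection{Removal of the damping}
In the next definition, each member of the family may live on its own probability space. The distribution $F$ is fixed.

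\begin{Definition}
A family of integrable forcing terms $\zeta$ is \emph{admissible} if it is uniformly integrable, the numbers $\beta=-\E\zeta$ are bounded below by some $\beta_0>0$, and
\[
 \lim_{m\to\infty}\ \sup_\zeta\ \E\Big|\frac1m\sum_{k<m}K^k\zeta+\beta\Big|=0 .
\]
\end{Definition}

\begin{Lemma}\label{lem:dec}
Given an admissible family and $\delta>0$, there is a constant $C_\delta$ such that each member can be written as
\begin{equation}\label{eq:dec}
 \zeta=-\beta+(1-K)\varphi+\rho,\qquad 0\le\varphi\le C_\delta,\qquad \E|\rho|\le\delta .
\end{equation}
\end{Lemma}
\begin{proof}
We have $\zeta=\frac1m\sum_{k<m}K^k\zeta+(1-K)\psi$ with $\psi=\frac1m\sum_{k<m}\sum_{l<k}K^l\zeta$. Choose $m$ so that the average is within $\delta/2$ of $-\beta$ in $L^1$, for all members. By Jensen's inequality $K$ preserves uniform integrability. Hence there is $C$ such that the truncation $\psi_C$ of $\psi$ to $[-C,C]$ satisfies $\E|\psi-\psi_C|\le\delta/4$ for all members. Take $\varphi=\psi_C+C$.
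\end{proof}

The following theorem is the central step of the paper.

\begin{Theorem}\label{thm:key}
Consider an admissible family.
\begin{enumerate}
\item[(a)] For each member, the minimal solution of \eqref{eq:V} satisfies $\E[X^-]=\beta$.
\item[(b)] For each member, let $X$ be any stationary solution with values in $(-\infty,\infty]$ and $\E[X^-]=\beta$. Then $X\ge X_\kappa$ and
\[
 \lim_{\kappa\uparrow1}\ \sup_\zeta\ \E\big[(X-X_\kappa)\wedge1\big]=0 .
\]
In particular, $X$ is the minimal solution, it is a.s.\ finite, and the laws of $X$ form a tight family.
\end{enumerate}
\end{Theorem}
\begin{proof}
\textit{Step 1: the conservation law.} Taking expectations in the damped equation gives
\begin{equation}\label{eq:cons}
 \E[X_\kappa^-]=\beta+(1-\kappa)\E[X_\kappa^+].
\end{equation}
Use the decomposition \eqref{eq:dec}. We have $\varphi\ge(\zeta-\rho)+\kappa K\varphi$, so the damped solution with forcing term $\zeta-\rho$ is at most $\varphi$ by Lemma \ref{lem:damped}(b). Lemma \ref{lem:damped}(c) then gives $X_\kappa\le C_\delta+R_\kappa|\rho|$. Hence
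\begin{equation}\label{eq:ui}
 \E\big[(X_\kappa^+-C_\delta)^+\big]\le\frac{\delta}{1-\kappa}\qquad\text{for all }\delta>0,\ \kappa<1 .
\end{equation}
Thus $\e_\kappa:=\sup_\zeta(1-\kappa)\E[X_\kappa^+]\le(1-\kappa)C_\delta+\delta$, and $\e_\kappa\to0$ as $\kappa\uparrow1$. Since $X_\kappa^-\le\zeta^-$, dominated convergence in \eqref{eq:cons} proves (a).

Now let $X$ be as in (b), and put $d_\kappa=X_\kappa^--X^-$. Since $X\ge X_\kappa$, \eqref{eq:cons} gives
\[
 d_\kappa\ge0,\qquad\E d_\kappa\le\e_\kappa .
\]

\textit{Step 2: the error is almost invariant.} Put $\Delta=X^+-X_\kappa^+\in[0,\infty]$ and $f=\Delta\wedge1$. The two equations give
\[
 K\Delta\le KX^+-\kappa KX_\kappa^+=X-X_\kappa=\Delta+d_\kappa .
\]
Therefore $Kf\le(K\Delta)\wedge1\le f+d_\kappa$. As $\E[Kf]=\E f$, we obtain
\[
 \E[(f-Kf)^+]=\E[(Kf-f)^+]\le\e_\kappa .
\]
The adjoint $K^*$ is a contraction on $L^2$, and $0\le f\le1$. Hence
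\[
 \|f-K^*f\|_2^2\le2\,\E[f(f-Kf)]\le2\e_\kappa .
\]
It follows that, for every bounded $\psi$,
\begin{equation}\label{eq:inv}
 \big|\E[f\,(1-K)\psi]\big|\le\sqrt{2\e_\kappa}\,\|\psi\|_\infty .
\end{equation}

\textit{Step 3: the error is small.} Where $X<0$, also $X_\kappa<0$ and $f=0$. Thus $fX^-=0$. We show that $X^-$ is bounded below by $\beta$, up to a term as in \eqref{eq:inv} and a term that is small in $L^1$.

Fix $\delta>0$ and a second damping parameter $\mu<1$, and put $\delta'=(1-\mu)\delta$. Write $X_\mu^+=h+h'$ with $h=X_\mu^+\wedge C_{\delta'}$. By \eqref{eq:ui}, $h'\ge0$ and $\E h'\le\delta$. The damped equation gives
\[
 X_\mu^-=X_\mu^+-\mu KX_\mu^+-\zeta\ge(1-K)X_\mu^+-\zeta .
\]
Together with \eqref{eq:dec}, this yields
\[
 X^-=X_\mu^--d_\mu\ \ge\ \beta+(1-K)(h-\varphi)-Kh'-\rho-d_\mu .
\]
Multiply by $f$, take expectations, and use \eqref{eq:inv}:
\[
 \beta_0\,\E f\le(C_\delta+C_{\delta'})\sqrt{2\e_\kappa}+2\delta+\e_\mu .
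\]
The right-hand side does not depend on $\zeta$. Let first $\kappa\uparrow1$, and then $\mu\uparrow1$ and $\delta\downarrow0$. Since $(X-X_\kappa)\wedge1\le f+d_\kappa$, the limit in (b) follows. It shows that $X=\lim_{\kappa\uparrow1}X_\kappa$ and $X<\infty$ a.s. Tightness follows because, for fixed $\kappa$, the variables $X_\kappa$ are bounded in $L^1$.
\end{proof}

\section{The queue as a Volterra equation}\label{sec:queue}

\subsection{The exact equation}
We work on the canonical space of the marked arrival process, with the flow of time shifts. Let $S$ be the counting measure of the entry times $s_j$. It arises from $A$ by a stationary displacement of the points, so it is stationary with intensity $\lambda$. By \eqref{eq:rec}, $s_j$ is nondecreasing in $j$. Hence $s_j\to\pm\infty$ as $j\to\pm\infty$, and the number
\[
 Q(t)=\#\{j:\ a_j\le t<s_j\}
\]
of waiting customers is finite. Again by \eqref{eq:rec}, at most $N$ customers are in service at any time, and exactly $N$ are in service when $Q(t)>0$. Thus $Q=(Z-N)^+$, and $Z\wedge N$ is the number in service.

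Put $\mathcal G_j=\sigma(A,\ \eta_i:i\le j)$. By construction $s_j$ is $\mathcal G_{j-1}$-measurable, while $\eta_j$ is independent of $\mathcal G_{j-1}$. Following \cite{KP,Re}, define
\[
 M(t)=\sum_{j\in\mathbb Z}\1_{\{s_j\le t\}}\big(\1_{\{\eta_j>t-s_j\}}-\Fb(t-s_j)\big).
\]
For fixed $t$ the terms are martingale differences in $j$. The series converges absolutely, since the sums of the two nonnegative parts both have mean $\lambda\int_0^\infty\Fb(x)\,dx=\lambda$. By orthogonality and Campbell's formula, for $t\ge0$,
\begin{equation}\label{eq:cov}
 \E[M(0)M(t)]=\E\int_{(-\infty,0]}F(-s)\Fb(t-s)\,S(ds)=\lambda\varrho(t).
\end{equation}
This identity uses nothing about $S$ except its intensity.

\begin{Proposition}\label{prop:queue}
The process $X^\lambda=(Z^\lambda-N_\lambda)/b_\lambda$ solves \eqref{eq:V} with the forcing term
\[
 \zeta^\lambda=-\beta_\lambda+\alpha^\lambda+M^\lambda/b_\lambda,\qquad\alpha^\lambda(t)=\int_{(0,\infty)}\widehat A^\lambda(t-x,t]\,F(dx).
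\]
Moreover, $\E[(X^\lambda)^-]=\beta_\lambda=-\E\zeta^\lambda$.
\end{Proposition}
\begin{proof}
By Fubini's theorem, the number of customers in service is
\[
 Z(t)\wedge N=M(t)+\int_{(-\infty,t]}\Fb(t-s)\,S(ds)=M(t)+\int_{(0,\infty)}S(t-x,t]\,F(dx).
\]
Its mean is $\lambda$, which is Little's law. Hence $\E(N-Z(0))^+=N-\lambda$. Next,
\begin{equation}\label{eq:balance}
 S(s,t]=A(s,t]+Q(s)-Q(t).
\end{equation}
Insert this above and add $Q(t)$ to both sides:
\[
 Z(t)=M(t)+\int_{(0,\infty)}A(t-x,t]\,F(dx)+\int_{(0,\infty)}Q(t-x)\,F(dx).
\]
Now subtract $N$, divide by $b_\lambda$, and recall that $F$ has mean one.
\end{proof}

\subsection{Convergence of the forcing term}
\begin{Lemma}\label{lem:adm}
Under (A1)--(A3), the family consisting of all $\zeta^\lambda$ and of $\zeta$ from \eqref{eq:zeta} is admissible. Consequently, $(X^\lambda(0))_\lambda$ is tight.
\end{Lemma}
\begin{proof}
For each $\e>0$ we have $v(x)\le\e x+C(\e)$. By (A2) and dominated convergence,
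\begin{equation}\label{eq:uiA}
 \lim_{C\to\infty}\ \sup_\lambda\int_{(0,\infty)}\E\big[(|\widehat A^\lambda(0,x]|-C)^+\big]F(dx)=0 .
\end{equation}
By Jensen's inequality, $(\alpha^\lambda)$ is uniformly integrable. The sum of the $K^k\alpha^\lambda$ telescopes:
\[
 \sum_{k<m}K^k\alpha^\lambda=\int\widehat A^\lambda(-x,0]\,F^{*m}(dx).
\]
Its $L^1$-norm is therefore at most $\e m+C(\e)$.

By \eqref{eq:cov}, $M^\lambda/b_\lambda$ is bounded in $L^2$. The probability measure $\pi_m=\frac1m\sum_{k<m}F^{*k}$ gives mass at most $U[0,2\ell]/m$ to any interval of length $2\ell$. Since $\varrho(t)$ decreases to $0$ as $|t|\to\infty$,
\[
 \E\Big|\frac1m\sum_{k<m}K^k\frac{M^\lambda}{b_\lambda}\Big|^2=\frac{\lambda}{b_\lambda^2}\iint\varrho(x-y)\,\pi_m(dx)\pi_m(dy)\le C\Big(\varrho(\ell)+\frac{U[0,2\ell]}m\Big).
\]
Let $m\to\infty$, and then $\ell\to\infty$ and $\e\downarrow0$. The same estimates hold for $\zeta$, because $L$ has centred stationary increments with $\E|L(x)-L(0)|\le v(x)$, and $G$ has covariance $\varrho$. This proves admissibility. Tightness follows from Proposition \ref{prop:queue} and Theorem \ref{thm:key}.
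\end{proof}

\begin{Proposition}\label{prop:clt}
Under (A1)--(A3), $\zeta^\lambda\to\zeta$ in finite-dimensional distributions.
\end{Proposition}
\begin{proof}
By \eqref{eq:uiA} and Lemma \ref{lem:int}, $\alpha^\lambda$ converges in finite-dimensional distributions to the integral in \eqref{eq:zeta}. It remains to show that $M^\lambda/\sqrt\lambda$ converges to $G$, asymptotically independently of the arrivals.

Fix times $t_1,\dots,t_k$ and reals $u_1,\dots,u_k$. Then $\sum_iu_iM^\lambda(t_i)=\sum_jH(s_j,\eta_j)$, where
\[
 H(s,y)=\sum_{i}u_i\1_{\{s\le t_i\}}\big(\1_{\{y>t_i-s\}}-\Fb(t_i-s)\big).
\]
The martingale differences $H(s_j,\eta_j)/\sqrt\lambda$ are bounded by $C/\sqrt\lambda$. Their conditional variances sum to $\lambda^{-1}\int\gamma\,dS^\lambda$, where $\gamma(s)=\E[H(s,\eta_0)^2]$. The function $\gamma$ is integrable, and $\int\gamma(s)\,ds=\sum_{i,l}u_iu_l\varrho(t_i-t_l)$.

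By Lemma \ref{lem:adm} and $b_\lambda/\lambda\to0$, we have $Q^\lambda(t)/\lambda\to0$ in probability. By \eqref{eq:balance}, $S^\lambda(s,t]/\lambda\to t-s$ in probability. The convergence also holds in $L^1$, since these variables are nonnegative with mean $t-s$. For a step function $\widetilde\gamma$,
\[
 \E\Big|\lambda^{-1}\int(\gamma-\widetilde\gamma)\,dS^\lambda\Big|\le\int|\gamma(s)-\widetilde\gamma(s)|\,ds .
\]
Since step functions are dense in $L^1(\R)$, we conclude that $\lambda^{-1}\int\gamma\,dS^\lambda\to\int\gamma(s)\,ds$ in $L^1$.

Restrict the sum to $|j|\le J_\lambda$, with $J_\lambda$ so large that the remainder, divided by $\sqrt\lambda$, tends to $0$ in $L^2$. The martingale central limit theorem \cite[Theorem 35.12]{Bil} now shows that $\sum_iu_iM^\lambda(t_i)/\sqrt\lambda$ converges in law to $\sum_iu_iG(t_i)$. (If the limiting variance is zero, this follows directly from \eqref{eq:cov}.)

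Finally, let $E_\lambda\in\sigma(A^\lambda)$ be events with probabilities bounded away from zero. They belong to every $\mathcal G_j$. Under $\P(\,\cdot\,|E_\lambda)$ the martingale property and the conditional variances are therefore unchanged, and convergence in probability is preserved. So the same limit holds conditionally on $E_\lambda$, which is the required asymptotic independence.
\end{proof}

\section{Limit distributions}\label{sec:lim}

\subsection{The steady state}
\begin{proof}[Proof of Theorem \ref{thm:1}]
Assertion (a) follows from Lemma \ref{lem:adm} and Theorem \ref{thm:key}.

For (b), fix $\kappa<1$. Let $X_\kappa^\lambda$ be the damped solution for $\zeta^\lambda$, with iterates $X_\kappa^{\lambda,(n)}$. For fixed $n$ the iterates are uniformly integrable, since $|X_\kappa^{\lambda,(n)}|\le\sum_{k\le n}K^k|\zeta^\lambda|$. Proposition \ref{prop:clt}, Lemma \ref{lem:int} and induction on $n$ show that
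\[
 \big(\zeta^\lambda,X_\kappa^{\lambda,(n)}\big)\to\big(\zeta,X_\kappa^{(n)}\big)
\]
in finite-dimensional distributions. By Lemma \ref{lem:damped}(a), the iterates approximate the damped solutions in $L^1$, uniformly in $\lambda$. Hence $X_\kappa^\lambda\to X_\kappa$ in finite-dimensional distributions.

By Proposition \ref{prop:queue}, Lemma \ref{lem:adm} and Theorem \ref{thm:key},
\[
 \sup_\lambda\E\big[|X^\lambda(t)-X_\kappa^\lambda(t)|\wedge1\big]+\E\big[|X(t)-X_\kappa(t)|\wedge1\big]\to0\qquad\text{as }\kappa\uparrow1 .
\]
By stationarity the left-hand side does not depend on $t$. This proves (b).
\end{proof}

\subsection{The time-dependent equation}
\begin{proof}[Proof of Theorem \ref{thm:3}]
Adding a constant less than $\beta$ to $\zeta$ preserves admissibility, so we may assume $g(\infty)=0$. All solutions are defined pathwise by the monotone iteration, so their equations hold for all $t$.

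\textit{Step 1: lower bound.} As in \cite{BBF}, we restart the damped stationary solution at time $0$. For $t\ge0$,
\[
 X_\kappa(t)=\zeta(t)+g_\kappa(t)+\kappa\int_{(0,t]}X_\kappa(t-x)^+F(dx),
\]
where
\[
 g_\kappa(t)=\kappa\int_{(t,\infty)}X_\kappa(t-x)^+F(dx),\qquad\E g_\kappa(t)\le\Fb(t)\,\E[X_\kappa^+]\to0 .
\]
Comparing with \eqref{eq:one}, we see that $D=(X_\kappa-Y)^+$ satisfies
\[
 D(t)\le|g(t)|+g_\kappa(t)+\kappa\int_{(0,t]}D(t-x)\,F(dx).
\]
We iterate this inequality. The remainder tends to zero in probability, because $D\le X_\kappa^++Y^-$, where $X_\kappa$ is integrable and $Y$ is locally bounded. Thus, a.s.,
\[
 D(t)\le\sum_{n\ge0}\kappa^n\int_{[0,t]}\big(|g|+g_\kappa\big)(t-x)\,F^{*n}(dx).
\]
As $t\to\infty$, dominated convergence shows that the contribution of $g$ tends to $0$ a.s., and that of $g_\kappa$ tends to $0$ in $L^1$. The law of $X(t)-X_\kappa(t)$ does not depend on $t$, and this difference tends to $0$ in probability as $\kappa\uparrow1$. Hence $(X(t)-Y(t))^+\to0$ in probability.

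\textit{Step 2: upper bound.} Let $0<\e<\beta/2$, and let $X^\e$ be the minimal solution with forcing term $\zeta+2\e$. Fix a path of $g$. Put $\Gamma=\sup_t|g(t)|$, and choose $t_0$ such that $g\le\e$ on $(t_0,\infty)$. Define
\[
 w(t)=\begin{cases}\Gamma\,U[0,t],&0\le t\le t_0,\\ \big(\Gamma\,U[0,t_0]-\e(t-t_0)\big)^+,&t>t_0 .\end{cases}
\]
For $t\le t_0$, the renewal equation gives $w(t)=\Gamma+\int_{(0,t]}w(t-x)F(dx)$. For $t>t_0$, we have $w(t-x)\le w(t)+\e x$ whenever $0\le x\le t$. Since $F$ has mean one, in both cases
\[
 w(t)+2\e\ge g(t)+\int_{(0,t]}w(t-x)\,F(dx).
\]
Therefore $V=X^\e+w$ satisfies
\[
 V(t)\ge\zeta(t)+g(t)+\int_{(0,t]}V(t-x)^+F(dx),\qquad t\ge0 .
\]
Induction along the iteration gives $Y\le V$. As $w$ has compact support, $Y(t)\le X^\e(t)$ for all large $t$, a.s. By Theorem \ref{thm:key}, the convex function $\e\mapsto X^\e(0)$ is a.s.\ finite on $(-\infty,\beta/2)$, and hence continuous at $0$. Letting $\e\downarrow0$ and using stationarity, we obtain $(Y(t)-X(t))^+\to0$ in probability.
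\end{proof}

\begin{Remark}\label{rem:Reed}
\normalfont
Let $L=cB$, $\sigma=1$ and $F_e(t)=\int_0^t\Fb(x)\,dx$. Suppose that the customers initially in service have i.i.d.\ residual times with law $F_e$, and that the rescaled initial state converges to $Y_0$. Then the process limit in \cite{Re} solves \eqref{eq:one} with
\[
 g=(\beta-Y_0^-)(1-F_e)+Y_0^+\Fb+B^0(F_e)-c\,\alpha_--G_- .
\]
Here $B^0$ is a Brownian bridge, and the last two terms remove the noise produced before time $0$. Namely, $\alpha_-(t)=\int_{(t,\infty)}(B(0)-B(t-x))F(dx)$, and $G_-$ is a continuous centred Gaussian process with covariance $\int_0^\infty F(s+x)\Fb(t+x)\,dx$ for $s\le t$. Since $|B(s)|=O(1+|s|)$, we have $\alpha_-(t)\to0$ a.s. The independent sum $G_-+\alpha_-$ has covariance $1-F_e(t)$ for $s\le t$. It is thus a Brownian motion evaluated at $1-F_e(t)$, and it tends to $0$ a.s. Hence $g(t)\to0$ a.s., and Theorem \ref{thm:3} applies.
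\end{Remark}

\appendix

\section{Convergence of integrals}

The following lemma is a variant of a result in \cite{CK}. It requires no path regularity, which is why $F$ may have atoms or be singular.

\begin{Lemma}\label{lem:int}
Let $V_n,V$ be random vectors and let $Y_n,Y$ be measurable $\R^d$-valued processes on $(0,\infty)$. Suppose that
\[
 (V_n,Y_n(x_1),\dots,Y_n(x_m))\to(V,Y(x_1),\dots,Y(x_m))
\]
in law for all $m$ and $x_1,\dots,x_m$, and that
\[
 \lim_{C\to\infty}\sup_n\int\E\big[(|Y_n(x)|-C)^+\big]F(dx)=0 .
\]
Then $(V_n,\int Y_n\,dF)\to(V,\int Y\,dF)$ in law.
\end{Lemma}
\begin{proof}
Truncating each coordinate to $[-C,C]$ changes the integrals by an amount that is small in $L^1$, uniformly in $n$. For $Y$ this follows from Fatou's lemma. So we may assume that all coordinates are bounded by $C$. Let $x_1,\dots,x_m$ be i.i.d.\ with law $F$, independent of everything else. Each coordinate of $\frac1m\sum_iY_n(x_i)-\int Y_n\,dF$ has $L^2$-norm at most $C/\sqrt m$, and the same holds for $Y$. For fixed $m$, conditioning on the $x_i$ and dominated convergence show that $(V_n,\frac1m\sum_iY_n(x_i))$ converges in law to $(V,\frac1m\sum_iY(x_i))$. Let $m\to\infty$.
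\end{proof}

\end{document}
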